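# Nonprecipitous Ideals under the Proper Forcing Axiom

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Proper Forcing Axiom does not imply that the nonstationary ideal on $\omega_1$ is precipitous. From one supercompact cardinal we build a model of PFA in which no ideal on $\omega_1$ belonging to $L(\mathcal P(\omega_1))$ is precipitous. The main tool is that any tower of normal filters on countable sets, of supercompact height, can be absorbed into the club filter on $\omega_1$ while PFA is being forced.

---

This paper concerns the nonstationary ideal $\mathrm{NS}$ on $\omega_1$ in models of PFA. Foreman, Magidor and Shelah [FMS] proved that Martin's Maximum makes $\mathrm{NS}$ saturated, and that $\mathrm{PFA}^+$ already makes it precipitous. Baumgartner's model of PFA satisfies $\mathrm{PFA}^+$. So $\mathrm{NS}$ is precipitous there, and it stays precipitous after any forcing that adds no $\omega_1$-sequences. As far as we know, it has remained open whether PFA alone makes $\mathrm{NS}$ precipitous.

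We show that it does not (Theorem 4.1). In our model of PFA, every generic ultrapower by $\mathrm{NS}$ is ill-founded, already below the image of $\omega_1$. No other ideal on $\omega_1$ in $L(\mathcal P(\omega_1))$ is precipitous either. We do not decide whether PFA implies the existence of a precipitous ideal outside $L(\mathcal P(\omega_1))$.

The closest earlier results are of two kinds. On the side of PFA, Veličković [V] showed that $\mathrm{NS}$ need not be saturated. Shelah [S, Chapter XVII] showed that Chang's Conjecture can fail, by bounding the canonical functions. Such a bound rules out presaturated ideals, but it is compatible with precipitous ones. On the side of precipitousness, it is shown in [FMS] that large cardinals alone do not make $\mathrm{NS}$ precipitous. Schimmerling and Veličković [SV] rule out precipitous ideals using collapsing functions, which they obtain in extender models. Those arguments do not produce models of PFA.

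Our approach combines two ideas of Burke [B]. The first is that a tower $\langle \mathcal F_x : x\in V_\kappa\rangle$ of inaccessible height comes from a single stationary set. We force PFA while keeping this set stationary, and we arrange that every generic ultrapower embedding $j$ by an ideal on $\omega_1$ satisfies
$$j''x\in j(C)\qquad\text{for all }x\in V_\kappa\text{ and all }C\in\mathcal F_x .$$
The second is Burke's way of refuting precipitousness: show that the generic ultrapower would contain the forcing that produced it. We choose a tower for which the displayed condition makes the ground model's $V_\kappa$ a countable element of the ultrapower. Since $\mathrm{NS}$ is definable over a generic extension of $V_\kappa$, this gives a contradiction.

The iteration uses Shelah's theory of properness relative to a stationary set and Baumgartner's proof of the consistency of PFA. For these and other background see [S] and [J]. Ideals on $\omega_1$ are proper, countably complete, and contain all singletons. The symbol $V_\gamma$ always denotes a level of the ground model.

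## 1. Towers and Stationary Sets

We begin with the definitions and the two known results on which the construction rests.

A filter on $\mathcal P(x)$ is *normal* if it is proper, contains $\{a\subseteq x: y\in a\}$ for each $y\in x$, and is closed under diagonal intersections indexed by $x$. A set $S\subseteq\mathcal P(x)$ is *stationary* if every $f:x^{<\omega}\to x$ has a member of $S$ closed under it. Normal filters are countably complete and extend the club filter. The club filter restricted to a stationary set is normal, and so are its projections. See [B, §1].

**Definition 1.1.** A *tower of height* $\kappa$ is a family $\mathcal F=\langle\mathcal F_x:x\in V_\kappa\rangle$ such that $\mathcal F_x$ is a normal filter on $\mathcal P(x)$ and, whenever $x\subseteq y$ and $C\subseteq\mathcal P(x)$,
$$C\in\mathcal F_x\iff\{a\subseteq y: a\cap x\in C\}\in\mathcal F_y .$$
It is a tower *on countable sets* if each $\mathcal F_x$ contains the set of countable subsets of $x$.

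The next fact is the part of [B, Theorem 3.3] that we need. We include the argument to show that it yields countable sets.

**Fact 1.2 (Burke).** *Let $\kappa$ be inaccessible and let $\mathcal F$ be a tower on countable sets of height $\kappa$. Then*
$$S_{\mathcal F}=\{a\subseteq V_\kappa: a\text{ is countable, and }a\cap x\in C\text{ whenever }x,C\in a\text{ and }C\in\mathcal F_x\}$$
*is stationary.*

*Proof.* Given $f:V_\kappa^{<\omega}\to V_\kappa$, take a limit $\beta<\kappa$ with $V_\beta$ closed under $f$. For $x,C\in V_\beta$ with $C\in\mathcal F_x$, the set $\{a\subseteq V_\beta:a\cap x\in C\}$ lies in $\mathcal F_{V_\beta}$. Two applications of normality give $S_{\mathcal F}\cap\mathcal P(V_\beta)\in\mathcal F_{V_\beta}$. Since $\mathcal F_{V_\beta}$ extends the club filter, some member of $S_{\mathcal F}$ is closed under $f$. $\square$

**Definition 1.3.** Let $S$ be a stationary set of countable subsets of an uncountable set $Z$. A poset $\mathbb Q$ is *$S$-proper* if, for all large regular $\chi$, the following holds for club many countable $N\prec H(\chi)$: if $N\cap Z\in S$, then every condition in $N\cap\mathbb Q$ has an $(N,\mathbb Q)$-generic extension.

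Every proper poset is $S$-proper. When we speak of $S$-properness in a generic extension, $S$ and $Z$ keep their ground model values.

**Fact 1.4 (Shelah [S, Chapter V]).** *An $S$-proper poset preserves $\omega_1$ and the stationarity of $S$. A countable support iteration whose iterands are forced to be $S$-proper is $S$-proper.*

## 2. A Tower That Captures $V_\kappa$

Here we build a tower whose filters put the whole of $V_\kappa$ into the target of an embedding. Throughout the section we assume that $\diamondsuit$ holds, that $\kappa$ is inaccessible, and that $A\subseteq V_\kappa$. The letters $\gamma,\gamma'$ range over limit ordinals strictly between $\omega_1$ and $\kappa$. Write
$$\mathfrak V_\gamma=(V_\gamma,\in,A\cap V_\gamma).$$

For $a\prec\mathfrak V_\gamma$, let $c(a)$ be the pair $(N,B)$ such that $(N,\in,B)$ is the transitive collapse of $(a,\in,A\cap a)$. For pairs consisting of a transitive set and a subset of it, write $(N,B)\trianglelefteq(N',B')$ if there is an ordinal $\rho$ with
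$$N=\{y\in N':\operatorname{rank}(y)<\rho\}\quad\text{and}\quad B=B'\cap N .$$
This relation is reflexive and transitive.

By $\diamondsuit$, fix $\langle(E_\alpha,B_\alpha):\alpha<\omega_1\rangle$ such that for all $E\subseteq\omega_1\times\omega_1$ and $B\subseteq\omega_1$ there are stationarily many $\alpha$ with $E\cap(\alpha\times\alpha)=E_\alpha$ and $B\cap\alpha=B_\alpha$. If $(\alpha,E_\alpha)$ is well-founded and extensional, let $D(\alpha)$ be the pair given by the transitive collapse of $(\alpha,E_\alpha,B_\alpha)$. Otherwise let $D(\alpha)=(\emptyset,\emptyset)$.

**Definition 2.1.** $S_\gamma=\{a\prec\mathfrak V_\gamma: a\text{ is countable and }c(a)\trianglelefteq D(a\cap\omega_1)\}$.

**Lemma 2.2.**

1. *$S_\gamma$ is stationary.*
2. *If $\gamma<\gamma'$, $a\in S_{\gamma'}$ and $\gamma\in a$, then $a\cap V_\gamma\in S_\gamma$.*

*Proof.* For (1), let $f:V_\gamma^{<\omega}\to V_\gamma$. Choose $Y\prec\mathfrak V_\gamma$ of size $\omega_1$ that contains $\omega_1$ as a subset and is closed under $f$. Fix a bijection $b:\omega_1\to Y$, and let $E$ and $B$ be the pullbacks under $b$ of $\in$ and $A$. For club many $\alpha$, the set $b''\alpha$ is elementary in $\mathfrak V_\gamma$, is closed under $f$, and meets $\omega_1$ in $\alpha$. Take such an $\alpha$ at which $(E,B)$ is guessed. Then $c(b''\alpha)=D(\alpha)$, so $b''\alpha\in S_\gamma$.

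For (2), $\gamma\in a$ gives $a\cap V_\gamma\prec\mathfrak V_\gamma$. Let $\pi$ be the collapsing map of $a$. Its restriction to $a\cap V_\gamma$ is the collapsing map of that set. By elementarity, $\operatorname{rank}(\pi(y))=\pi(\operatorname{rank}(y))$ for $y\in a$. Hence $c(a\cap V_\gamma)\trianglelefteq c(a)$, with $\rho=\pi(\gamma)$. Finally, $a$ and $a\cap V_\gamma$ have the same intersection with $\omega_1$. $\square$

**Lemma 2.3.** *There is a tower $\mathcal F$ on countable sets of height $\kappa$ such that $S_\gamma\in\mathcal F_{V_\gamma}$ for all $\gamma$. It is definable over $(V_\kappa,\in,A)$ from the parameter $D$.*

*Proof.* For $x\subseteq V_\gamma$, let
$$\mathcal F^\gamma_x=\{C\subseteq\mathcal P(x):\{a\in S_\gamma:a\cap x\notin C\}\text{ is nonstationary}\}.$$
By Lemma 2.2(1) this is a normal filter, and it contains the set of countable subsets of $x$.

Suppose $\gamma<\gamma'$ and $C\in\mathcal F^\gamma_x$, as witnessed by $f:V_\gamma^{<\omega}\to V_\gamma$. For club many $a\subseteq V_{\gamma'}$, we have $\gamma\in a$ and $a\cap V_\gamma$ is closed under $f$. If such an $a$ lies in $S_{\gamma'}$, then $a\cap x\in C$ by Lemma 2.2(2). Thus $\mathcal F^\gamma_x\subseteq\mathcal F^{\gamma'}_x$.

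Since $\kappa$ is inaccessible, $\mathcal F^\gamma_x$ is constant for all large $\gamma<\kappa$. Let $\mathcal F_x$ be this constant value. For $x\subseteq y$, the condition in Definition 1.1 holds between $\mathcal F^\gamma_x$ and $\mathcal F^\gamma_y$ for all large $\gamma$, so it holds between $\mathcal F_x$ and $\mathcal F_y$. Also $S_\gamma\in\mathcal F^\gamma_{V_\gamma}\subseteq\mathcal F_{V_\gamma}$. All quantifiers in the construction range over $V_\kappa$. $\square$

If $M$ is a possibly ill-founded model of ZFC in which $\omega_1^M$ is well-founded, then $H(\omega_1)^M$ is well-founded as well. We identify it with its transitive collapse. For such an $M$ and $j:W\to M$, the expression "$j''x\in j(C)$" means that some $M$-element of $j(C)$ has exactly the $j(y)$, $y\in x$, as its $M$-elements.

**Lemma 2.4.** *Let $W$ be $V$ or a generic extension of $V$ with the same $\omega_1$. In some generic extension of $W$, let $j:W\to M$ be elementary, with $\omega_1^M$ well-founded. Suppose that $j''V_\gamma\in j(S_\gamma)$ for all $\gamma$. Then $(V_\kappa,A)\in H(\omega_1)^M$.*

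*Proof.* Let $\delta=\omega_1^V$. The embedding fixes all reals, and hence all ordinals below $\delta$.

Fix $\gamma$, and let $b$ be the member of $j(S_\gamma)$ given by the hypothesis. In $M$, the intersection of $b$ with $\omega_1^M$ is a countable ordinal, and this ordinal is $\delta$. The pair $c(b)^M$ belongs to $H(\omega_1)^M$. It gives a transitive structure isomorphic to $\mathfrak V_\gamma$, so it equals $(V_\gamma,A\cap V_\gamma)$. By elementarity and the absoluteness of $\trianglelefteq$,
$$(V_\gamma,A\cap V_\gamma)\trianglelefteq j(D)(\delta).$$

The right side does not depend on $\gamma$. Write it as $(N,B)$. Then $\kappa\le N\cap\mathrm{Ord}<\omega_1^M$, and
$$V_\kappa=\{y\in N:\operatorname{rank}(y)<\kappa\},\qquad A=B\cap V_\kappa .$$
Both sets therefore belong to $H(\omega_1)^M$. $\square$

*Remark.* The tower of Lemma 2.3 is not precipitous. Otherwise Lemma 2.4 would apply to its generic ultrapower $j:V\to M$. We would get $j(\kappa)>\kappa$, and the tower, being definable over $(V_\kappa,\in,A)$, would belong to $M$. But [B, Lemma 4.1] says that a precipitous tower of inaccessible height whose generic embeddings move that height is not in its generic ultrapower. Burke's example used a supercompact cardinal, whereas this one needs only an inaccessible and $\diamondsuit$.

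## 3. Forcing PFA Along a Tower

We now turn an arbitrary tower on countable sets into a part of the club filter on $\omega_1$.

Let $\kappa$ be supercompact. By [L] there is a function $\ell:\kappa\to V_\kappa$ such that, for every set $z$ and every cardinal $\lambda$, there is an elementary $i:V\to M^*$ with critical point $\kappa$, $i(\kappa)>\lambda$, ${}^\lambda M^*\subseteq M^*$ and $i(\ell)(\kappa)=z$. Fix such an $\ell$, and a well-ordering $\lhd$ of $V_\kappa$ of order type $\kappa$.

**Theorem 3.1.** *Let $\mathcal F$ be a tower on countable sets of height $\kappa$. There is a $\kappa$-c.c. poset $\mathbb P\subseteq V_\kappa$, definable over $(V_\kappa,\in,\mathcal F,\ell,\lhd)$, that preserves $\omega_1$ and forces the following.*

1. *For all $x\in V_\kappa$ and $C\in\mathcal F_x$, there is a continuous $\subseteq$-increasing sequence $\langle a_\xi:\xi<\omega_1\rangle$ of countable members of $C$ whose union is $x$.*
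2. *$\kappa=\omega_2$ and PFA holds.*

Given $x\in V_\kappa$ and $C\in\mathcal F_x$, let $\mathbb Q(x,C)$ consist of all continuous $\subseteq$-increasing sequences $\langle a_\xi:\xi\le\alpha\rangle$, where $\alpha<\omega_1$ and each $a_\xi$ is a member of $C$ that is countable in $V$. Repetitions are allowed, and the order is end extension. We use this definition in generic extensions, with $C$ unchanged.

**Lemma 3.2.** *In any $S_{\mathcal F}$-proper extension of $V$, the poset $\mathbb Q(x,C)$ is $S_{\mathcal F}$-proper and adds a sequence as in Theorem 3.1(1).*

*Proof.* A condition can be prolonged to any greater countable length by repeating its last term. If $a$ is its last term and $y\in x$, then in $V$ the fineness and countable completeness of $\mathcal F_x$ give a countable member of $C$ containing $a\cup\{y\}$. So the conditions whose last term contains $y$ are dense. It remains to prove $S_{\mathcal F}$-properness.

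Let $N\prec H(\chi)$ be countable, with $x,C,\mathbb Q(x,C)\in N$ and $N\cap V_\kappa\in S_{\mathcal F}$. The definition of $S_{\mathcal F}$ gives $N\cap x\in C$, and this set is countable in $V$.

Below a given condition in $N$, build a descending $\omega$-sequence of conditions in $N$ that meets every dense set in $N$. By the two density observations, its union is a continuous sequence of length $N\cap\omega_1$ whose terms have union $N\cap x$. Putting $N\cap x$ on top gives an $(N,\mathbb Q(x,C))$-generic condition. $\square$

*Proof of Theorem 3.1.* Let $\langle(x_\beta,C_\beta):\beta<\kappa\rangle$ list in $\lhd$-increasing order all pairs $(x,C)$ with $x\in V_\kappa$ and $C\in\mathcal F_x$. Define a countable support iteration $\langle\mathbb P_\beta,\dot{\mathbb Q}_\beta:\beta<\kappa\rangle$ as follows.

- At stage $\beta+1$, force with $\mathbb Q(x_\beta,C_\beta)$.
- At a limit stage $\beta$, force with $\ell(\beta)$ if this is a $\mathbb P_\beta$-name that is forced to be a proper poset.
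- At all other stages, force trivially.

Conditions are partial functions with countable domain, and $\lhd$ is used to choose names. Let $\mathbb P=\mathbb P_\kappa$.

Each $\mathbb P_\beta$ with $\beta<\kappa$ belongs to $V_\kappa$, and $\mathbb P$ is their union. The usual $\Delta$-system argument shows that $\mathbb P$ is $\kappa$-c.c. Properness of posets of size less than $\kappa$ is computed correctly below $\kappa$, so $\mathbb P$ is definable as required.

By Fact 1.4, Lemma 3.2 and induction, every $\mathbb P_\beta$ with $\beta\le\kappa$ is $S_{\mathcal F}$-proper. Hence $\omega_1$ is preserved, and the successor stages give (1). By (1), every ordinal below $\kappa$ has size at most $\omega_1$ in the extension. So $\kappa=\omega_2$.

For PFA we follow Baumgartner's argument (see [J, Chapter 31]). Let $G\subseteq\mathbb P$ be generic. In $V[G]$, let $\mathbb Q$ be a proper poset whose underlying set is an ordinal, and let $\langle E_\xi:\xi<\omega_1\rangle$ be dense subsets of it. Choose a name $\dot{\mathbb Q}$ for $\mathbb Q$ that is forced by every condition to be proper.

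Take $i:V\to M^*$ as above, with $i(\ell)(\kappa)=\dot{\mathbb Q}$. Take $\lambda$ so large that $M^*$ agrees that $\dot{\mathbb Q}$ is forced to be proper, and that the restriction of $i$ to the underlying set of $\mathbb Q$ is in $M^*$. The first $\kappa$ stages of $i(\mathbb P)$ are those of $\mathbb P$, and stage $\kappa$ is $\dot{\mathbb Q}$. Thus
$$i(\mathbb P)\cong\mathbb P*\dot{\mathbb Q}*\dot{\mathbb R}$$
for some $\dot{\mathbb R}$.

Force over $V[G]$ to obtain a generic $G*H*H'$ for this poset, and lift $i$ to an elementary embedding $i:V[G]\to M^*[G*H*H']$. The set $i''H$ belongs to the target model. It generates a filter on $i(\mathbb Q)$ that meets each $i(E_\xi)$. Since $\omega_1<\kappa$, these are all the terms of $i(\langle E_\xi:\xi<\omega_1\rangle)$. By elementarity, $V[G]$ contains a filter on $\mathbb Q$ that meets every $E_\xi$. $\square$

**Corollary 3.3.** *Let $W=V[G]$ be the extension of Theorem 3.1. Let $I\in W$ be an ideal on $\omega_1$, let $U\subseteq I^+$ be generic over $W$, and let $j:W\to M$ be the ultrapower by $U$. If $\omega_1^M$ is well-founded, then $j''x\in j(C)$ for all $x\in V_\kappa$ and $C\in\mathcal F_x$.*

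*Proof.* Let $\delta=\omega_1^W$. The ultrafilter $U$ is nonprincipal and countably complete for sequences in $W$. So $j$ fixes every ordinal below $\delta$, and $\delta<\omega_1^M$. Moreover, if $a$ is countable in $W$, then the $M$-elements of $j(a)$ are exactly the $j(y)$ with $y\in a$.

Let $\vec a=\langle a_\xi:\xi<\omega_1\rangle$ be as in Theorem 3.1(1). The term $j(\vec a)_\delta$ belongs to $j(C)$. By continuity it is the union of the sets $j(a_\xi)$ for $\xi<\delta$, and that union is $j''x$. $\square$

## 4. Proof of Nonprecipitousness

**Theorem 4.1.** *Let $\kappa$ be supercompact. There is a generic extension $W$, by a poset of size $\kappa$, that satisfies PFA and has the following properties. Let $I\in W$ be any ideal on $\omega_1$, let $U\subseteq I^+$ be generic over $W$, and let $M$ be the ultrapower of $W$ by $U$.*

1. *If $I\in L(\mathcal P(\omega_1))^W$, then $M$ is ill-founded.*
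2. *If $I$ is definable with parameters over $H(\omega_2)^W$, then $\omega_1^M$ is ill-founded.*

*In particular, $\mathrm{NS}\restriction S$ is not precipitous in $W$ for any stationary $S\subseteq\omega_1$.*

*Proof.* First add a Cohen subset of $\omega_1$. This forces $\diamondsuit$ and, being small forcing, keeps $\kappa$ supercompact. Call the resulting model $V$.

Choose $\ell$ and $\lhd$ as in Section 3, and let $A\subseteq V_\kappa$ code both. Let $\mathcal F$ be the tower that Lemma 2.3 gives for this $A$, and let $\mathbb P$ be the poset that Theorem 3.1 gives for $\mathcal F$. Then $\mathbb P$ is definable over $(V_\kappa,\in,A)$ from the parameter $D$.

Let $G\subseteq\mathbb P$ be generic and put $W=V[G]$. Then $W$ satisfies PFA. Since $\mathbb P\subseteq V_\kappa$ is $\kappa$-c.c. and $\kappa=\omega_2^W$,
$$H(\omega_2)^W=\{\tau^G:\tau\in V_\kappa\text{ is a }\mathbb P\text{-name}\}.\tag{$*$}$$

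Write $K=L(V_\kappa\cup\{A\})$, and let $K_\eta$ be its $\eta$-th level. Since $A$ codes a well-ordering of $V_\kappa$ of type $\kappa$, the class $K$ is an inner model of $V$ satisfying ZFC and $|V_\kappa|=\kappa$.

Fix $I$, $U$ and $M$. Assume that $\omega_1^M$ is well-founded, since otherwise both conclusions hold. Let $\eta$ be its order type. Corollary 3.3 gives $j''V_\gamma\in j(S_\gamma)$ for all $\gamma$, where $j:W\to M$ is the ultrapower map. By Lemma 2.4,
$$(V_\kappa,A)\in H(\omega_1)^M .$$
In particular, $\kappa<\eta$.

*Claim 1.* $K_\eta$ is a model of ZFC.

*Proof of Claim.* Every real $r\in W$ lies in an extension of $V$ by some $\mathbb P_\beta$ with $\beta<\kappa$. There $\kappa$ is still measurable, so $r^\#$ exists. Hence $\omega_1^W$ is inaccessible in $L[r]$.

It follows that $W$ satisfies "$L_{\omega_1}(y)\models\mathrm{ZF}$ for every countable transitive set $y$". So $M$ satisfies this too. Apply it to $y=V_\kappa\cup\{A\}$. The model $H(\omega_1)^M$ is transitive and has height $\eta$, so $L_{\omega_1}(y)^M=K_\eta$. Choice holds there because $A$ codes $\lhd$. $\square$ Claim.

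*Claim 2.* $I\notin K_\eta[G]$.

*Proof of Claim.* We have $\mathbb P\in K_\eta\subseteq V$, so $G$ is generic over $K_\eta$. By $(*)$, the model $K_\eta[G]$ contains $H(\omega_2)^W$ as an element.

Suppose that $I\in K_\eta[G]$. Then $I^+\in K_\eta[G]$, and $U$ is generic over $K_\eta[G]$ because it is generic over $W$. By Claim 1, $K_\eta[G][U]$ is a transitive model of ZFC of height $\eta$. It contains the linear order
$$({}^{\omega_1}\omega_1)^W/U .$$
This is a well-ordering of type $\eta$. But a transitive model of ZFC contains the order type of every well-ordering that belongs to it, which is a contradiction. $\square$ Claim.

Any ideal definable with parameters over $H(\omega_2)^W$ belongs to $K_\eta[G]$. So Claim 2 proves (2). The next claim, together with Claim 2, proves (1).

*Claim 3.* If $M$ is well-founded and $I\in L(\mathcal P(\omega_1))^W$, then $I\in K_\eta[G]$.

*Proof of Claim.* Identify $M$ with its transitive collapse. It is an inner model containing $(V_\kappa,A)$, so $K\subseteq M$. Since $\eta$ is a cardinal of $M$ above $\kappa$, we get $(\kappa^+)^K\le\eta$.

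By $(*)$, $L(\mathcal P(\omega_1))^W\subseteq K[G]$. So $I$ has a $\mathbb P$-name $\dot I\in K$. Working in $K$, let
$$\sigma=\{(\tau,p):\tau\in V_\kappa\text{ is a }\mathbb P\text{-name},\ p\in\mathbb P,\ p\Vdash\tau\in\dot I\}.$$
By $(*)$ again, $\sigma^G=I$. Now $\sigma\subseteq V_\kappa$, so condensation for $L(V_\kappa\cup\{A\})$ shows that $\sigma$ is constructed before stage $(\kappa^+)^K$. Hence $\sigma\in K_\eta$ and $I\in K_\eta[G]$. $\square$ Claim.

Finally, $\mathrm{NS}\restriction S$ is definable over $H(\omega_2)^W$ from $S$, so (2) applies to it. $\square$

*Remarks.*

1. The forcing has size $\kappa$, so measurable, Woodin and supercompact cardinals above $\kappa$ are preserved. Adding such cardinals to PFA therefore still does not make $\mathrm{NS}$ precipitous.

2. For an arbitrary ideal on $\omega_1$ in $W$, the proof shows that $\omega_2^W$ is countable in every well-founded generic ultrapower. So $W$ has no presaturated ideal on $\omega_1$, definable or not. This part needs only a bound on the canonical functions, as in Shelah's work. The failure of precipitousness uses the stronger fact that the structure $(V_\kappa,A)$ itself is countable in the ultrapower.
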